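\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cO{\mathcal{O}}
\def\fp{\mathfrak{p}}
\def\fP{\mathfrak{P}}
\def\hh{\hat{h}}
\def\ord{\operatorname{ord}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Gal{\operatorname{Gal}}
\def\Lie{\operatorname{Lie}}
\def\Reg{\operatorname{Reg}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Large Primes in Denominators on Elliptic Curves]{Large Primes in the Denominators of Points on Elliptic Curves}
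\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over a number field. We prove that, for every $A>0$, the $S$-integral points of $E$ have canonical height $O\big(1+\sum_{\fp\in S}N\fp^2(\log N\fp)^{-A}\big)$, uniformly in $S$. Hence the denominator of a point of large height $h$ has a prime factor of norm greater than $h^{1/3}(\log h)^A$, whatever the rank of $E$. The underlying local estimate is an elliptic counterpart of Stewart's bound for $\ord_p(a^{p-1}-1)$, and improves the trivial bound for elliptic Wieferich exponents by an arbitrary power of $\log p$. The proof enlarges the Mordell--Weil group by a theorem of Im and Larsen, and applies Baker's method to a reduced basis of the kernel of reduction.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field and let $E/K$ be the elliptic curve
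\[
y^2=x^3+\alpha x+\beta,\qquad \alpha,\beta\in\cO_K,
\]
with origin $O$ and canonical height $\hh$. Fix a nonconstant function $f\in K(E)$, for example $f=x$. For a point $R\in E(K)$ that is not a pole of $f$, put
\[
\mathcal S_f(R):=\{\fp:\ord_\fp f(R)<0\}.
\]
By the theorem of Siegel and Mahler \cite{Mahler}, the largest norm of a prime in $\mathcal S_f(R)$ tends to infinity with $\hh(R)$. The expected rate of growth is given by the following consequence of Vojta's form of the $abc$ conjecture \cite{Vojta}.

\begin{conjecture}\label{conj}
We have $\hh(R)\ll_{E,K,f}1+\sum_{\fp\in\mathcal S_f(R)}\log N\fp$.
\end{conjecture}

Our main result is an unconditional inequality of the same additive shape.

\begin{theorem}\label{thm:global}
Let $A>0$. For every $R\in E(K)$ that is not a pole of $f$,
\[
\hh(R)\ll_{E,K,f,A}1+\sum_{\fp\in\mathcal S_f(R)}\frac{N\fp^2}{(\log N\fp)^A}.
\]
In particular, if $\hh(R)$ is sufficiently large, then $\mathcal S_f(R)$ contains a prime with
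\[
N\fp>\hh(R)^{1/3}\big(\log\hh(R)\big)^A.
\]
\end{theorem}

\begin{remark}
This falls well short of Conjecture \ref{conj}, which would give the exponent $1$ in place of $1/3$. The new feature is an exponent that does not depend on the curve, the field or the rank. We make no claim that the implied constants are effective.
\end{remark}

There have been two approaches to quantitative forms of the Siegel--Mahler theorem. The first uses linear forms in logarithms of algebraic numbers; see Coates \cite{Coates} and Hajdu--Herendi \cite{HH}. Its height bounds are effective, but they are at least exponential in the number of primes, so the resulting lower bound for the largest prime is smaller than any power of $\hh(R)$. The second uses $p$-adic elliptic logarithms. In this way Bertrand \cite{Bertrand} obtained a power of $\hh(R)$ for curves with complex multiplication. Later estimates for such linear forms include those of R\'emond--Urfels \cite{RU}, of Fuchs--Pham \cite{FP}, and of Hirata-Kohno, whose bound is applied to $S$-integral points by Bosser--Surroca \cite{BS}. In the applications of this approach that are known to us, the exponent of $\hh(R)$ tends to $0$ as the rank grows.

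We deduce Theorem \ref{thm:global} from an estimate at a single prime. For $R\neq O$, set
\[
\nu_\fp(R):=\max\{0,-\tfrac12\ord_\fp x(R)\}.
\]

\begin{theorem}\label{thm:local}
Let $A>0$. There are a constant $c$ and a finite set of primes of $K$, both depending only on $E$, $K$ and $A$, such that for every other prime $\fp$ and every $R\in E(K)\setminus\{O\}$,
\[
\nu_\fp(R)\le c\,\frac{N\fp^2}{(\log N\fp)^A}\left(1+\frac{\log(1+\hh(R))}{\log N\fp}\right)^{c}.
\]
\end{theorem}

Theorem \ref{thm:local} is nontrivial even for the multiples of one point. Let $K=\Q$, let $P\in E(\Q)$ have infinite order, and write $N_p:=\#E(\F_p)$. The integer $\nu_p(N_pP)$ is the elliptic analogue of $\ord_p(a^{p-1}-1)$, as in Silverman's work \cite{SilW} on Wieferich primes. A comparison of heights bounds it by $O(p^2/\log p)$, while Theorem \ref{thm:local} gives
\[
\nu_p(N_pP)\ll_{E,P,A}\frac{p^2}{(\log p)^A}.
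\]
For the multiplicative group, Stewart \cite{Stewart}, using estimates of Yu \cite{Yu}, saved the larger factor $\exp(\log p/52\log\log p)$. This proved Erd\H{o}s's conjecture that the largest prime factor of $2^n-1$, divided by $n$, tends to infinity. A power gain for almost all $n$ was recently obtained in \cite{AlmostAll}. For the elliptic divisibility sequence $(D_n)$, where $D_n^2$ is the denominator of $x(nP)$, Akbary and Yazdani \cite{AY} proved conditional lower bounds for the largest prime factor. We obtain the following dichotomy.

\begin{corollary}\label{cor:eds}
Let $A>0$. For every sufficiently large $n$, at least one of the following holds:
\begin{enumerate}
\item $D_n$ has a prime factor greater than $n(\log n)^A$.
\item There is a multiple $N\le 2n(\log n)^A$ of $n$ such that $N_p=N$ for more than $(\log n)^A$ primes $p$.
\end{enumerate}
\end{corollary}

We cannot exclude the second alternative, which concerns the elliptic twins of Kowalski \cite{Kowalski}. So we do not prove the elliptic analogue of Erd\H{o}s's conjecture itself.

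The proof of Theorem \ref{thm:local} has three steps. Let $p$ be the rational prime below $\fp$. First, we consider independent points $Q_1,\ldots,Q_g$ that all reduce to the origin. We show that, for coefficients $b_i$ bounded by a fixed power of $p$,
\begin{equation}\label{eq:sketch}
\nu_\fp(b_1Q_1+\cdots+b_gQ_g)\ll\prod_{i=1}^g\frac{\hh(Q_i)}{\log p}.
\end{equation}
This step is Baker's method in the form developed by Philippon and Waldschmidt \cite{PW}, with the Baker--Coates device for controlling derivatives. We give the proof in full because we need the exact dependence on $p$.

Second, we do not move a basis of $E(K)$ into the kernel of reduction by multiplying each generator by $\#E(\F_\fp)$, which would cost a factor $N\fp^2$ per generator. The kernel has index $O(N\fp)$, so Minkowski's second theorem gives points $Q_i$ with $\prod\hh(Q_i)\ll N\fp^2$. This plays the role of the pigeonhole argument on residue classes in Yu's work.

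After these two steps, each additional independent point improves the bound by a factor $\log p$. Adding superfluous logarithms for this purpose is Stewart's idea \cite{Stewart}. In his setting they are small primes, whereas $E(K)$ has finite rank. The third step therefore uses points over extensions of $K$, chosen so that the residue field at $\fp$ does not grow. A theorem of Im and Larsen \cite{IL}, together with compactness, provides a finite supply of such points that serves almost all $\fp$ at once.

\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects the facts we need on formal groups, lattices, zero estimates and interpolation. Section \ref{sec:forms} proves \eqref{eq:sketch}. In Section \ref{sec:local} we construct the auxiliary points and prove Theorem \ref{thm:local}. Theorem \ref{thm:global} and Corollary \ref{cor:eds} are proved in Section \ref{sec:global}.

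\subsection*{List of notation and conventions}
\begin{enumerate}
\item The absolute logarithmic Weil height is $h$, and $\hh(R)=\frac12h(x(R))+O(1)$.
\item A finite family of algebraic numbers has \emph{size at most $\xi$} if there is a positive integer $d\le e^\xi$ such that, after multiplication by $d$, its members are algebraic integers whose conjugates have absolute value at most $e^\xi$.
\item A finite place $v$ of a number field $L\supseteq K$ is \emph{good} if it is unramified over $\Q$ and does not divide $2(4\alpha^3+27\beta^2)$. Its residue characteristic is $p$, and we normalize $v(p)=1$.
\item We put $\cO:=\End_{\overline K}(E)$ and $\epsilon:=\operatorname{rank}_\Z\cO\in\{1,2\}$. An endomorphism is identified with the scalar by which it acts on the tangent space. For $\lambda\in\cO^g$ and $Q\in E^g$ we write $\lambda\cdot Q:=\sum\lambda_iQ_i$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

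In this section and the next, $L\supseteq K$ is a number field over which all endomorphisms of $E$ are defined, and we assume that $\cO$ is $\Z$ or a maximal imaginary quadratic order. Implied constants depend only on $E$, $L$ and the rank or dimension involved.

\subsection{The formal group}\label{sec:formal}

Let $\partial$ be the invariant derivation with $\partial x=2y$ and $\partial y=3x^2+\alpha$. The functions $u:=1/x$ and $w:=y/x^2$ vanish at $O$ and satisfy
\begin{equation}\label{eq:ode}
\partial u=-2w,\qquad \partial w=-1-3\alpha u^2-4\beta u^3.
\end{equation}
Their expansions $u(z)$ and $w(z)$ in the formal logarithm $z$ therefore have the form $\sum_k c_kz^k/k!$ with $c_k\in\cO_K$.

Let $v$ be a good place of $L$, and let $E_1(L_v)$ be the kernel of reduction. Since $p\ge3$, we have $v(k!)\le(k-1)/2$ for $k\ge1$. Hence $u(z)$ and $w(z)$ converge to $v$-adic integers for $v(z)\ge1$, and on this disc
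\begin{equation}\label{eq:lipschitz}
v\big(u(z)-u(z')\big)\ge v(z-z'),\qquad v\big(w(z)-w(z')\big)\ge v(z-z').
\end{equation}
By \cite[IV.6.4 and VII.2.2]{AEC}, the formal logarithm is a group isomorphism $\log_v$ from $E_1(L_v)$ onto this disc. It is $\cO$-linear, and for $R\in E_1(L_v)$ we have
\begin{equation}\label{eq:log}
v(\log_vR)=\nu_v(R),\qquad u(R)=u(\log_vR),\qquad w(R)=w(\log_vR).
\end{equation}
In particular $E_1(L_v)$ is torsion-free.

For $\xi\in L^\times$ we have Liouville's inequality $v(\xi)\log p\le[L:\Q]h(\xi)$. Since $\hh\gg1$ on the non-torsion points of $E(L)$, every such point satisfies
\begin{equation}\label{eq:liouville}
\nu_v(R)\log p\ll\hh(R).
\end{equation}

Finally, we record the addition law in the coordinates $u,w$. For $Q=(x_Q,y_Q)$ with $x_Q\ne0$, put
\[
G_Q:=(1-x_Qu)^2,\qquad N_Q:=(x_Q+\alpha u)(1+x_Qu)+2\beta u^2-2y_Qw,
\]
and put $G_O:=u$, $N_O:=1$. Then, as functions of $Z\in E$,
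\begin{equation}\label{eq:addition}
u(Q+Z)=\frac{G_Q(Z)}{N_Q(Z)},
\end{equation}
and $N_Q(O)$, which is $x_Q$ or $1$, is nonzero. This applies to every $Q\in E_1(L_v)$.

\subsection{Lattices and algebraic subgroups}

By an \emph{$\cO$-lattice} we mean a finitely generated torsion-free $\cO$-module $M$ with a Euclidean norm on $M\otimes\R$ such that $\|b\lambda\|=|b|\,\|\lambda\|$ for $b\in\cO$. We put
\[
\Reg(M):=\operatorname{covol}(M)^{2/\epsilon}.
\]
Suppose that $\cO$-independent vectors $\lambda_1,\ldots,\lambda_s$ span a submodule of finite index $m$. Then their Gram determinant $\Gamma$, which is Hermitian if $\epsilon=2$, satisfies
\begin{equation}\label{eq:gram}
\Gamma\asymp m^{2/\epsilon}\Reg(M).
\end{equation}

\begin{lemma}\label{lem:minkowski}
Let $M$ be an $\cO$-lattice of rank $s$. There are $\cO$-independent $\lambda_1,\ldots,\lambda_s\in M$ and a positive integer $m\ll1$ such that
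\[
\prod_{k=1}^s\|\lambda_k\|^2\ll\Reg(M),
\]
and such that every $\lambda\in M$ satisfies $m\lambda=\sum_kc_k\lambda_k$ with $c_k\in\cO$ and $|c_k|\ll\|\lambda\|/\|\lambda_k\|$.
\end{lemma}

\begin{proof}
Let $\lambda_k$ be a shortest vector that is $\cO$-independent of $\lambda_1,\ldots,\lambda_{k-1}$. Its length is at most the successive minimum of $M$ of index $\epsilon(k-1)+1$. So the first inequality follows from Minkowski's second theorem.

Let $m$ be the index of $\sum\cO\lambda_k$ in $M$. By \eqref{eq:gram} and Hadamard's inequality,
\[
\prod_k\|\lambda_k\|^2\ll m^{-2/\epsilon}\,\Gamma\le m^{-2/\epsilon}\prod_k\|\lambda_k\|^2.
\]
Thus $m\ll1$ and $\Gamma\gg\prod\|\lambda_k\|^2$. The second bound shows that the distance from $\lambda_k$ to the $(\cO\otimes\R)$-span of the other vectors is $\gg\|\lambda_k\|$, which gives the estimate for $c_k$.
\end{proof}

Let $H\subset E^g$ be a connected algebraic subgroup of codimension $s\ge1$, and put
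\[
M_H:=\{\lambda\in\cO^g:\lambda\cdot H=0\}.
\]
For $J\subseteq\{1,\ldots,g\}$ with $\#J=s$, let $E^J\subseteq E^g$ be the product of the factors indexed by $J$. Let $\delta_J(H)$ be the order of $H\cap E^J$ if this group is finite, and $0$ otherwise. This is the degree of the projection of $H$ to the factors outside $J$, and it is nonzero for at least one $J$.

\begin{lemma}\label{lem:degree}
Let $a_1,\ldots,a_g>0$, and give $\cO^g$ the norm $\|\lambda\|^2=\sum a_j|\lambda_j|^2$. Then $M_H$ has rank $s$, and
\[
\Reg(M_H)\asymp\sum_{\#J=s}\delta_J(H)\prod_{j\in J}a_j.
\]
\end{lemma}

\begin{proof}
Write $M=M_H$. Since $E^g/H$ is isogenous to $E^s$, the module $M$ has rank $s$, and $H$ is the identity component of the common kernel $\Hom_\cO(\cO^g/M,E)$ of its elements. The module $\cO^g/M$ is torsion-free, hence projective. So this kernel is a direct factor of $E^g$. It is therefore connected and equals $H$.

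Let $M_J$ be the projection of $M$ to $\cO^J$. Then $H\cap E^J=\Hom_\cO(\cO^J/M_J,E)$. This group is finite exactly when $M_J$ has finite index. In that case its order is $[\cO^J:M_J]^{2/\epsilon}$, because $\#E[\mathfrak b]=[\cO:\mathfrak b]^{2/\epsilon}$ for every nonzero ideal $\mathfrak b$.

Now take $s$ independent vectors of $M$, spanning a submodule of index $m$, and let $d_J$ be their minor with columns $J$. If $d_J\neq0$, then $|d_J|^\epsilon=m[\cO^J:M_J]$. Thus $|d_J|^2=m^{2/\epsilon}\delta_J(H)$ for every $J$. By the Cauchy--Binet formula, the Gram determinant of these vectors is $\sum_J|d_J|^2\prod_{j\in J}a_j$. We conclude by \eqref{eq:gram}.
\end{proof}

\subsection{A zero estimate}

We use the following case of Philippon's theorem \cite[Th\'eor\`eme 2.1]{Philippon}. It is obtained by expressing the multidegrees of $H\subset(\mathbb P^2)^g$ in terms of the numbers $\delta_J(H)$.

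\begin{theorem}[Philippon]\label{thm:philippon}
Let $W$ be a subspace of $\Lie E^g_\C$, let $\Sigma\subset E^g(\C)$ be a finite set containing the origin, and let $T,d_1,\ldots,d_g$ be positive integers. Suppose that a form of multidegree $(d_1,\ldots,d_g)$ is not identically zero on $E^g$, and vanishes to order at least $gT+1$ along $W$ at every sum of $g$ elements of $\Sigma$. Then there is a connected algebraic subgroup $H$ of some codimension $s\ge1$ such that
\[
T^{\dim W-\dim(W\cap\Lie H)}\cdot\#\big((\Sigma+H)/H\big)\cdot\sum_{\#J=s}\delta_J(H)\prod_{j\in J}d_j^{-1}\ll1.
\]
\end{theorem}

\subsection{Interpolation}

The next lemma is a standard approximate Schwarz lemma.

\begin{lemma}\label{lem:schwarz}
Let $v$ be a good place, and let $\varphi(\zeta)=\sum c_k\zeta^k\in L_v[[\zeta]]$ with $v(c_k)\ge k/2$. Let $S,T$ be positive integers, and suppose that $v(\varphi^{(j)}(n))\ge\rho$ for all integers $0\le n<S$ and $0\le j<T$. Then for every $n\in\Z$,
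\[
v(\varphi(n))\ge\min\{ST/2,\ \rho-T-S^2T\}.
\]
\end{lemma}

\begin{proof}
Let $\Pi:=\prod_{0\le n<S}(\zeta-n)^T$. Dividing each monomial $\zeta^k$ by this monic integer polynomial, we obtain $\varphi=\Pi\psi+r$ with $\deg r<ST$. Only the terms with $k\ge ST$ contribute to $\psi$, so $v(\psi(n))\ge ST/2$ for all $n\in\Z$.

Put $\Pi_n:=\Pi/(\zeta-n)^T$. By partial fractions, $r=\sum_{0\le n<S}\Pi_nr_n$, where $r_n$ is the Taylor polynomial of degree $T-1$ of $\varphi/\Pi_n$ at $n$. The first $T$ Taylor coefficients of $\varphi$ at $n$ have valuation at least $\rho-T$. Since $v(n-n')\le S$ for distinct $n,n'\in[0,S)$, those of $1/\Pi_n$ have valuation at least $-S^2T$. Hence all coefficients of $r$ have valuation at least $\rho-T-S^2T$.
\end{proof}

\section{Linear forms in the kernel of reduction}\label{sec:forms}

\begin{proposition}\label{prop:forms}
Let $v$ be a good place of $L$. Let $Q_1,\ldots,Q_g\in E(L)\cap E_1(L_v)$ be $\cO$-independent, and let $b\in\cO^g$ be nonzero. Let $B\ge3$ be an upper bound for all $|b_i|$ and all $\hh(Q_i)$, and put
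\[
\kappa:=\left\lceil\frac{\log B}{\log p}\right\rceil,\qquad a_i:=\frac{\hh(Q_i)}{\log p}.
\]
Then
\[
\nu_v(b_1Q_1+\cdots+b_gQ_g)\ll_{E,L,g}\kappa^{g+3}a_1\cdots a_g.
\]
\end{proposition}

The proof occupies this section and is by induction on $g$. Write $Q=(Q_1,\ldots,Q_g)$ and $\nu:=\nu_v(b\cdot Q)$. By \eqref{eq:liouville}, we have $1\ll a_i\le B$. After renumbering, we may assume that $v(b_g)$ is the least of the $v(b_i)$. Then $b_g\ne0$ and
\[
v(b_g)\le\ord_p|b_g|^2\le2\kappa.
\]
If $g=1$, then \eqref{eq:log} and \eqref{eq:liouville} give $\nu=v(b_1)+\nu_v(Q_1)\ll\kappa a_1$. From now on $g\ge2$.

\subsection{Set up}

Let $C$ be a large integer, to be chosen in terms of $E$, $L$ and $g$. Until it is fixed, implied constants do not depend on it. Define
\[
S:=C\kappa,\qquad U:=C^{3(g-1)+1/2}S^ga_1\cdots a_g,\qquad T:=\lceil C^3SU\rceil,\qquad d_i:=\lfloor U/a_i\rfloor.
\]
For $C$ large we have $U\ge1$ and $1\le d_i\ll U$. Once $C$ is fixed, $S^2T\ll\kappa^{g+3}a_1\cdots a_g$. So we may assume that
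\begin{equation}\label{eq:assume}
\nu\ge5S^2T.
\end{equation}

Let $u_i,w_i,\partial_i$ be the copies of $u,w,\partial$ on the $i$-th factor of $E^g$. Let $W\subset\Lie E^g$ be the hyperplane $\sum b_iz_i=0$. It has the basis
\[
\Delta_i:=\partial_i-\frac{b_i}{b_g}\,\partial_g\qquad(1\le i<g),
\]
whose coefficients are $v$-integral. For $\tau\in\Z_{\ge0}^{g-1}$ we write $\Delta^\tau:=\prod\Delta_i^{\tau_i}$ and $|\tau|:=\sum\tau_i$.

\subsection{The auxiliary function}

Consider a function
\[
\Phi:=\sum_{0\le\mu_i\le d_i}c_\mu\,u_1^{\mu_1}\cdots u_g^{\mu_g}
\]
with unknown coefficients $c_\mu\in\Z$. For an integer $n\ge0$, formula \eqref{eq:addition} gives
\[
\Psi_n(Z):=\Phi(nQ+Z)\prod_iN_{nQ_i}(Z_i)^{d_i}=\sum_\mu c_\mu\prod_iG_{nQ_i}(Z_i)^{\mu_i}N_{nQ_i}(Z_i)^{d_i-\mu_i}.
\]
By the Leibniz rule, if $\Delta^{\tau'}\Phi(nQ)=0$ for all $|\tau'|<|\tau|$, then
\begin{equation}\label{eq:leibniz}
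\Delta^\tau\Psi_n(O)=\Delta^\tau\Phi(nQ)\prod_iN_{nQ_i}(O)^{d_i}.
\end{equation}
Put
\[
\Xi:=\frac{\log C}{C}\,ST\log p.
\]

\begin{lemma}\label{lem:size}
Let $0\le n\le gCS$ and $|\tau|<(g+1)T$. The coefficients of $\Delta^\tau\Psi_n(O)$, as a linear form in the $c_\mu$, form a family in $L$ of size $O(\Xi)$. The number $\prod_iN_{nQ_i}(O)^{d_i}$ has height $O(\Xi)$.
\end{lemma}

\begin{proof}
The polynomials $G_{nQ_i}$ and $N_{nQ_i}$ have degree at most $2$ in $(u_i,w_i)$, and their coefficients have size $O(1+n^2\hh(Q_i))$. So the products that occur in $\Psi_n$ have degree $O(U)$, and the family of all their coefficients has size
\[
\ll\sum_id_i\big(1+n^2\hh(Q_i)\big)\ll C^2S^2U\log p\ll\Xi.
\]
The same bound holds for the height of $\prod_iN_{nQ_i}(O)^{d_i}$.

By \eqref{eq:ode}, the operator $b_g\Delta_i$ preserves integrality of the coefficients and raises degrees by at most $2$. On polynomials of degree $O(T)$, it multiplies the sum of the absolute values of the coefficients by $O(BT)$ in each complex embedding. Applying $\Delta^\tau$ and taking the constant term therefore adds $O(T\log(BT))$ to the size. Since $\log(BT)\ll\log C+\kappa\log p$ and $S=C\kappa$, this is $O(\Xi)$.
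\end{proof}

We impose the conditions $\Delta^\tau\Psi_n(O)=0$ for $0\le n<S$ and $|\tau|<(g+1)T$. These are $O(ST^{g-1})$ linear equations over $L$, and hence $O(ST^{g-1})$ equations over $\Q$ after expansion in an integral basis. The number of unknowns is
\[
\prod_i(d_i+1)>\frac{U^g}{a_1\cdots a_g}=C^{1/2}S\,(C^3SU)^{g-1}\gg C^{1/2}ST^{g-1},
\]
and its logarithm is $O(\Xi)$. For $C$ large there are at least twice as many unknowns as equations. Siegel's lemma then gives a nonzero solution with $\log\max|c_\mu|\ll\Xi$, which we fix. By \eqref{eq:leibniz} and induction on $|\tau|$,
\begin{equation}\label{eq:zeros}
\Delta^\tau\Phi(nQ)=0\qquad\text{for }0\le n<S,\ |\tau|<(g+1)T.
\end{equation}

\subsection{Extrapolation}

\begin{lemma}\label{lem:extrapolate}
If $C$ is large enough, then $\Delta^\tau\Phi(nQ)=0$ for $0\le n\le gCS$ and $|\tau|\le gT$.
\end{lemma}

\begin{proof}
Each $\Delta^\tau\Phi$ is a polynomial in the $u_i,w_i$ with $v$-integral coefficients. Substituting the series of Section \ref{sec:formal} turns it into a power series $\Phi_\tau$ in $g$ variables, all of whose partial derivatives at the origin are $v$-integral. Let $z:=(\log_vQ_1,\ldots,\log_vQ_g)$, so that $\Delta^\tau\Phi(nQ)=\Phi_\tau(nz)$.

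Let $z'$ be obtained from $z$ by replacing $z_g$ with $-\sum_{i<g}(b_i/b_g)z_i$. All coordinates of $z'$ have valuation at least $1$. By \eqref{eq:log} and \eqref{eq:assume},
\[
v(z_g-z_g')=\nu-v(b_g)\ge4S^2T.
\]
So \eqref{eq:lipschitz} gives, for all $\tau$ and all $n\in\Z$,
\begin{equation}\label{eq:close}
v\big(\Phi_\tau(nz)-\Phi_\tau(nz')\big)\ge4S^2T.
\end{equation}

Fix $\tau$ with $|\tau|\le gT$, and put $\varphi(\zeta):=\Phi_\tau(\zeta z')$. The coefficient of $\zeta^k$ in $\varphi$ has valuation at least $k-v(k!)\ge k/2$. Since $\sum_{i\le g}z_i'\partial_i=\sum_{i<g}z_i\Delta_i$, the number $\varphi^{(j)}(n)$ is a $v$-integral combination of the $\Phi_{\tau'}(nz')$ with $|\tau'|=|\tau|+j$. By \eqref{eq:zeros} and \eqref{eq:close}, Lemma \ref{lem:schwarz} applies with $\rho=4S^2T$. Using \eqref{eq:close} once more, we obtain
\begin{equation}\label{eq:small}
v\big(\Delta^\tau\Phi(nQ)\big)\ge ST/2\qquad\text{for }n\in\Z,\ |\tau|\le gT.
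\end{equation}

Suppose that the lemma fails for some $n\le gCS$, and choose $\tau$ with $\Delta^\tau\Phi(nQ)\neq0$ and $|\tau|$ minimal. By \eqref{eq:leibniz}, Lemma \ref{lem:size} and the bound for the $c_\mu$, this element of $L^\times$ has height $O(\Xi)$. Liouville's inequality and \eqref{eq:small} give $ST\log p\ll\Xi$. That is, $C\ll\log C$, which is false for large $C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:forms}}

Fix an embedding $L\subset\C$. In projective coordinates $(X_i:Y_i:Z_i)$ on the $i$-th factor, $\Phi\prod X_i^{d_i}$ is a form of multidegree $(d_1,\ldots,d_g)$. It is not identically zero on $E^g$, because the $u_i$ are algebraically independent. No $Y_i$ vanishes at any of the points $nQ$, so near these points the form is represented by $\Phi$ times a regular function. By Lemma \ref{lem:extrapolate}, Theorem \ref{thm:philippon} applies with $\Sigma=\{nQ:0\le n\le CS\}$.

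Let $H$ be the resulting subgroup and $s$ its codimension. Since the $Q_i$ are $\cO$-independent and $M_H\neq0$, the points of $\Sigma$ are distinct modulo $H$. Using $d_j\le U/a_j$ and Lemma \ref{lem:degree}, we find that
\begin{equation}\label{eq:obstruction}
T^{\dim W-\dim(W\cap\Lie H)}\,CS\,\Reg(M_H)\ll U^s.
\end{equation}
Lemma \ref{lem:degree} also shows that $\Reg(M_H)\gg1$.

If $\Lie H\not\subseteq W$, then the exponent of $T$ in \eqref{eq:obstruction} is $s$. As $T\ge U$, we get $C\ll1$, which is false for large $C$. Hence $\Lie H\subseteq W$. Then $b\in M_H$, the exponent is $s-1$, and
\begin{equation}\label{eq:descent}
\Reg(M_H)\ll\frac{U^s}{CS\,(C^3SU)^{s-1}}=C^{3(g-s)-1/2}S^{g-s}a_1\cdots a_g.
\end{equation}
If $s=g$, then $\Reg(M_H)\asymp a_1\cdots a_g$, and \eqref{eq:descent} gives $C^{1/2}\ll1$. This too is false for large $C$.

We now fix $C$ so that all the preceding requirements are met. Then $1\le s<g$ and $\Reg(M_H)\ll\kappa^{g-s}a_1\cdots a_g$. Apply Lemma \ref{lem:minkowski} to $M_H$, obtaining $\lambda_1,\ldots,\lambda_s$ and $m$. The points $Q_k':=\lambda_k\cdot Q$ are $\cO$-independent and lie in $E(L)\cap E_1(L_v)$. By \eqref{eq:liouville} and the Cauchy--Schwarz inequality, the numbers $a_k':=\hh(Q_k')/\log p$ satisfy $1\ll a_k'\le g\|\lambda_k\|^2$. Therefore
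\[
a_1'\cdots a_s'\ll\kappa^{g-s}a_1\cdots a_g.
\]
Moreover, $m\,(b\cdot Q)=\sum_kb_k'Q_k'$ with $b_k'\in\cO$ and $|b_k'|\ll\|b\|\ll B^{3/2}$. So all $|b_k'|$ and $\hh(Q_k')$ are at most $B^{O(1)}$, and the parameter $\kappa$ of the new linear form is at most a constant times the old one. The induction hypothesis gives
\[
\nu\le\nu_v\big(m\,(b\cdot Q)\big)\ll\kappa^{s+3}a_1'\cdots a_s'\ll\kappa^{g+3}a_1\cdots a_g.
\]
This completes the proof of Proposition \ref{prop:forms}.\qed

\section{The local bound}\label{sec:local}

\subsection{Auxiliary points}

We use the following case of the main theorem of \cite{IL}.

\begin{theorem}[Im--Larsen]\label{thm:IL}
Let $F$ be a field of characteristic $0$ all of whose finite extensions are cyclic. Then every elliptic curve over $F$ has infinite rank over $F$.
\end{theorem}

\begin{lemma}\label{lem:auxiliary}
For every $r\ge1$, there is a finite Galois extension $L/K$ such that $E(L^\sigma)$ has rank at least $r$ for every $\sigma\in\Gal(L/K)$.
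\end{lemma}

\begin{proof}
Let $\tilde\sigma\in\Gal(\overline K/K)$. Theorem \ref{thm:IL} applies to its fixed field, so $\tilde\sigma$ fixes an $r$-tuple of independent points of $E(\overline K)$. The stabilizer of this tuple is an open subgroup containing $\tilde\sigma$. By compactness, finitely many such stabilizers cover $\Gal(\overline K/K)$. Take for $L$ a finite Galois extension over which the corresponding tuples are defined.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Suppose first that all endomorphisms of $E$ are defined over $K$, and that $\cO$ is $\Z$ or a maximal order. In this case we prove the theorem with $N\fp^{2/\epsilon}$ in place of $N\fp^2$.

Choose $L$ as in Lemma \ref{lem:auxiliary} with $r\ge2A$, and discard the finitely many $\fp$ that lie below a place of $L$ that is not good. Let $\fp$ be any other prime, let $v$ be a place of $L$ above it, and let $\sigma\in\Gal(L/K)$ be the Frobenius element at $v$. The group $\Lambda:=E(L^\sigma)$ is a finitely generated $\cO$-module that contains $E(K)$. Its $\cO$-rank $g$ is at least $A$. There are only finitely many possibilities for $\Lambda$, so constants that depend on $\Lambda$ or on $g$ are bounded in terms of $E$, $K$ and $A$.

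Let $M:=\Lambda\cap E_1(L_v)$. It is torsion-free, so $\hh^{1/2}$ makes it an $\cO$-lattice. Since $\sigma$ fixes $\Lambda$, reduction modulo $v$ maps $\Lambda$ into $E(\F_\fp)$. Hence
\[
[\Lambda:M]\le\#E(\F_\fp)\ll N\fp,\qquad\text{and so}\qquad\Reg(M)\ll N\fp^{2/\epsilon}.
\]
By Lemma \ref{lem:minkowski}, there are $\cO$-independent points $Q_1,\ldots,Q_g\in M$ with
\[
\hh(Q_1)\cdots\hh(Q_g)\ll N\fp^{2/\epsilon}.
\]
Each $\hh(Q_i)$ is $\gg1$, and therefore also $\ll N\fp^2$.

We may assume that $\nu_\fp(R)>0$, so that $R\in M$. The same lemma gives $mR=\sum b_iQ_i$ with $m\ge1$ and $|b_i|\ll\hh(R)^{1/2}$. We apply Proposition \ref{prop:forms} with $B\ll N\fp^2(1+\hh(R))$. Since $\log p\asymp\log N\fp$, it gives
\[
\nu_\fp(R)\le\nu_v(mR)\ll\left(1+\frac{\log(1+\hh(R))}{\log N\fp}\right)^{g+3}\frac{N\fp^{2/\epsilon}}{(\log N\fp)^g}.
\]
As $g\ge A$, this proves the claim, and with it the theorem for curves without complex multiplication.

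Now let $E$ have complex multiplication, and let $K'$ be the compositum of $K$ with the CM field. Over $K'$, the curve $E$ is isogenous to a curve whose endomorphism ring is the maximal order \cite[Proposition 5.3]{Rubin}. The isogeny multiplies $\hh$ by its degree. At all but finitely many primes $\fP$ of $K'$ it is an isomorphism on formal groups, so it preserves $\nu_\fP$ on the kernel of reduction. We apply the case already proved to the isogenous curve, with $\epsilon=2$ and $\fP\mid\fp$. Since $N\fp\le N\fP\le N\fp^2$, the theorem follows.\qed

\section{The global bounds}\label{sec:global}

We use Siegel's theorem in the following form \cite[Theorem IX.3.1]{AEC}: the contribution of any fixed place to $h(x(R))$ is $o(\hh(R))$ as $\hh(R)\to\infty$ in $E(K)$. So for any fixed finite set $\mathcal S_0$ of primes,
\begin{equation}\label{eq:siegel}
\sum_{\fp\notin\mathcal S_0}\nu_\fp(R)\log N\fp=\big([K:\Q]+o(1)\big)\hh(R).
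\end{equation}

\subsection{Proof of Theorem \ref{thm:global}}

We begin with $f=x$. We may assume that $H:=\hh(R)$ is large. Apply Theorem \ref{thm:local} with $A+1$ in place of $A$, and let $\mathcal S_0$ be the exceptional set.

There are $O(H^{1/4})$ primes with $N\fp\le H^{1/4}$. Together they contribute $O(H^{3/4}(\log H)^c)=o(H)$ to \eqref{eq:siegel}. For the remaining primes, the last factor in Theorem \ref{thm:local} is bounded. Only primes in $\mathcal S_x(R)$ contribute at all, so
\[
H\ll\sum_{\fp\in\mathcal S_x(R)\setminus\mathcal S_0}\frac{N\fp^2}{(\log N\fp)^A}.
\]

For general $f$, let $R_0\in E(\overline K)$ be a pole of $f$, and put $K':=K(R_0)$. Outside a finite set that does not depend on $R$, every prime $\fP$ of $K'$ with $R\equiv R_0\pmod\fP$ has the following two properties.
\begin{enumerate}
\item The prime $\fp$ of $K$ below $\fP$ lies in $\mathcal S_f(R)$. Indeed, $1/f$ is regular and vanishes along the section $R_0$ over a nonempty open subset of $\operatorname{Spec}\cO_{K'}$.
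\item We have $N\fP=N\fp$. This is clear if $R_0=O$. Otherwise, for all but finitely many $\fP$, the coordinates of $R_0$ generate $\F_\fP$ over $\F_\fp$, and they are congruent to the coordinates of $R$.
\end{enumerate}
Since $\hh(R)\ll1+\hh(R-R_0)$, the first assertion follows from the case $f=x$, applied to $R-R_0\in E(K')$.

Finally, suppose that every prime of $\mathcal S_f(R)$ has norm at most $X:=H^{1/3}(\log H)^A$. The first assertion, with $3A+1$ in place of $A$, gives
\[
H\ll\frac{X^3}{(\log X)^{3A+1}}\ll\frac{H}{\log H}.
\]
So $H$ is bounded. This proves the second assertion.\qed

\subsection{Proof of Corollary \ref{cor:eds}}

Let $\mathcal S_0$ consist of the primes that are not good, together with the exceptional primes of Theorem \ref{thm:local} for the exponent $4A+2$. Call $p\notin\mathcal S_0$ \emph{primitive} for $n$ if $P$ has order exactly $n$ modulo $p$. We bound the contribution of the other primes as in \cite{SilW}.

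If $p\notin\mathcal S_0$ divides $D_n$ and is not primitive, then $p\mid D_{n/\ell}$ for some prime $\ell\mid n$. By \eqref{eq:log}, we then have $\nu_p(nP)=\nu_p((n/\ell)P)+\ord_p\ell$. So these primes contribute at most
\[
\sum_{\ell\mid n}\log(\ell D_{n/\ell})\le n^2\hh(P)\sum_\ell\ell^{-2}+O(\log n)
\]
to \eqref{eq:siegel} with $R=nP$. Since $\sum_\ell\ell^{-2}<1/2$, for all large $n$ we have
\begin{equation}\label{eq:primitive}
\sum_{p\text{ primitive for }n}\nu_p(nP)\log p\ge\tfrac12n^2\hh(P).
\end{equation}

Suppose that alternative (1) fails. If $p$ is primitive for $n$, then $n\mid N_p$. By the Hasse bound, $n/2\le p\le n(\log n)^A$ and $N_p\le2n(\log n)^A$ for large $n$. Theorem \ref{thm:local} shows that each term of \eqref{eq:primitive} is $O(n^2(\log n)^{-2A-1})$. Hence there are $\gg(\log n)^{2A+1}$ primitive primes. On these primes $N_p$ takes at most $2(\log n)^A$ values, so some value is taken $\gg(\log n)^{A+1}$ times. This gives alternative (2) for all large $n$.\qed

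\end{document}
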